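\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Dcris}{\mathbb{D}_{\mathrm{cris}}}
\newcommand{\DdR}{\mathbb{D}_{\mathrm{dR}}}

\begin{document}

\title[Gross--Zagier at critical slope: a direct proof]
{A direct proof of the $p$-adic Gross--Zagier formula at critical slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

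\begin{abstract}
B\"uy\"ukboduk, Pollack and Sasaki obtained a $p$-adic Gross--Zagier formula for the critical slope stabilization of an ordinary newform by deforming Heegner cycles and heights to large weight, where they invoke a non-ordinary $p$-adic Gross--Zagier formula. We prove their theorem without deforming cycles or heights and without assuming any $p$-adic Gross--Zagier formula. The proof rests on two observations. The derivative of the Rankin kernel is overconvergent, and the local heights at $p$ come from a single overconvergent form whose de Rham class is controlled by the splitting of the Hodge filtration. The slope plays no role.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, and regard $\overline{\QQ}$ as a subfield of both $\mathbb{C}$ and $\overline{\QQ}_p$. Let $f\in S_k(\Gamma_0(N))$ be a normalized newform, with $k\geq 2$ even, $N\geq 3$ and $p\nmid N$. Write $\alpha,\beta$ for the roots of $X^2-a_p(f)X+p^{k-1}$. We assume that $\alpha\neq\beta$ and that $f^\beta=f(q)-\alpha f(q^p)$ is not $\theta$-critical. This means that $f^\beta$ is not the image of an overconvergent form of weight $2-k$ under $\theta^{k-1}=(q\frac{d}{dq})^{k-1}$. The case of main interest is that of critical slope, $v_p(\beta)=k-1$, where $\alpha$ is a unit and $\alpha\neq\beta$ is automatic. All coefficients lie in a sufficiently large finite extension $E$ of $\Qp$.

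Let $K$ be an imaginary quadratic field of odd discriminant $-D<-3$ in which every prime dividing $Np$ splits. Let $V_f$ be the self-dual twist of the $p$-adic representation of $f$, and let $z_f\in H^1_{\rm f}(K,V_f)$ be the class of the Heegner cycle. The line $D_\beta\subset\Dcris(V_f)$ on which $\varphi=p^{-k/2}\beta$ is a complement to $\Fil^0$, by \cite[Proposition 2.11]{Bel}. It therefore determines a cyclotomic height pairing $h^{\rm Nek}_{\beta,K}$ on $H^1_{\rm f}(K,V_f)$, as in \cite{Nek93}.

\subsection{Results}
Let $L^{\rm Kob}_{p,\beta}(f_{/K},s)$ be the $p$-adic $L$-function of \cite{BPS}. Its definition is recalled in \S\ref{ss:interp}.

\begin{theorem}\label{thm:main}
With the hypotheses above,
\[
\frac{d}{ds}L^{\rm Kob}_{p,\beta}(f_{/K},s)\Big|_{s=\frac k2}
=\Big(1-\frac{p^{\frac k2-1}}{\beta}\Big)^{4}\,
\frac{h^{\rm Nek}_{\beta,K}(z_f,z_f)}{(4D)^{\frac k2-1}}.
\]
\end{theorem}

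When $v_p(\beta)=k-1$ this is the main theorem of B\"uy\"ukboduk, Pollack and Sasaki \cite[Theorem 1.1.1]{BPS}, with the same hypotheses. It is proved in \S\ref{sec:proof}.

\begin{remark}
For a unit root the formula is due to Perrin-Riou \cite{PR} and Nekov\'a\v{r} \cite{Nek95}; see also \cite{Shn}. Kobayashi \cite{Kob} treated elliptic curves at supersingular primes. The proof in \cite{BPS} starts from a formula for non-ordinary forms of higher weight, announced by Kobayashi. It passes to the limit in a Coleman family, using a universal Heegner class and a height pairing on Selmer complexes over that family. More recently B\"uy\"ukboduk and Neamti \cite{BN}, following a suggestion in \cite{BDV}, treated non-critical slopes by means of Beilinson--Flach elements, the formula of \cite{BDP} and an Euler system argument. They assume $p\nmid 6h_K$ and a big image condition, and they need a non-vanishing hypothesis to determine the constant. We use none of these formulas or constructions.
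\end{remark}

\begin{remark}
Some sources have an additional sign $(-1)^{k/2-1}$; see the discussion in \cite[\S1.2]{Shn}. The sign of our height pairing is fixed by Theorem~\ref{thm:away}. It is the sign for which the formula at a unit root has the shape above, as in \cite[Remark 1.1.3]{BPS}.
\end{remark}

\subsection{Strategy}
We compare an analytic and a geometric kernel, as in \cite{GZ,PR,Nek95}. From these papers we take two classical computations, neither of which involves $\beta$: Rankin's formula for critical values (Theorem~\ref{thm:rankin}) and the intersection numbers away from $p$ (Theorem~\ref{thm:away}). We also use Coleman's theory of overconvergent forms and the crystalline comparison theorem.

At critical slope, the functional $\lambda$ that extracts the coefficient of $f^\beta$ is defined on overconvergent forms, but not on all $p$-adic modular forms. This affects both kernels.

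\begin{itemize}
\item The Rankin kernel is not overconvergent along the cyclotomic line. But the two-variable $p$-adic $L$-function vanishes on the central line, so we may differentiate along any transversal line, as Greenberg and Stevens did \cite{GS}. We choose a line lying in one of Loeffler's slices \cite{Loe}, on which the kernel is an overconvergent family. This family vanishes in weight $k$, so its derivative is overconvergent. (The same principle is used in \cite{DPV}.)

\item We must show that $\lambda$ kills the local heights at $p$. Earlier proofs estimate these heights, and we compute them. They are values at CM points of Coleman primitives of the Hecke translates of one overconvergent form $\phi$. By the definition of the height, the $f$-component of the de Rham class of $\phi$ lies in $D_\beta$. On this line $U_p$ acts by $p^{k-1}/\beta=\alpha$, and hence $\lambda(\phi)=0$.
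\end{itemize}

For $k=2$, the description of local heights by Coleman integrals is due to Coleman and Gross \cite{CG} and Besser \cite{Bes}. Bordignon and Hassan \cite{BH} give a version with coefficients for $p$-adically uniformized Shimura curves. We prove the version we need in Lemma~\ref{lem:local}. Our handling of Coleman primitives at CM points follows \cite[\S3]{BDP}.

\section{Notation and set up}

Put $r=k/2-1$, fix a prime $\p$ of $K$ above $p$, and normalize $\log_p$ by $\log_p p=0$. We write $U=U_p$. It acts on arbitrary $q$-series and sequences by $(Uc)(m)=c(pm)$. Set
\[
\cE=1-p^{k-2}/\beta^2,\qquad \cE^*=1-p^{k-1}/\beta^2=1-\alpha/\beta .
\]

\subsection{The functional $\lambda$}
Let $M_k^\dagger$ be the space of overconvergent forms of weight $k$ and tame level $\Gamma_0(N)$. It is an increasing union of Banach spaces $B$, on which the $T_\ell$ ($\ell\nmid Np$) are continuous and $U$ is compact. For $m=m_0p^n$ with $m_0$ prime to $Np$, put $\bT_m=T_{m_0}U^n$, so that $a_m(\psi)=a_1(\bT_m\psi)$.

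The generalized eigenspace of $f^\beta$ in $M_k^\dagger$, for $U$ and the $T_\ell$, consists of classical forms \cite[Proposition 2.11]{Bel}. Since $f$ is new and $\alpha\neq\beta$, it is a line. Riesz theory gives a Hecke-stable decomposition
\[
B=Ef^\beta\oplus B'\oplus B'' ,
\]
where $B'$ is a finite-dimensional sum of other generalized eigenspaces and $(U/\beta)^n\to0$ on $B''$. Let $\lambda\colon M_k^\dagger\to E$ be the coefficient of $f^\beta$. Since $(\beta-\alpha)f=\beta f^\beta-\alpha f^\alpha$, we have
\begin{equation}\label{eq:classical}
\lambda(g)=\frac{\text{coefficient of $f$ in $g$}}{\cE^*}\qquad\text{for } g\in M_k(\Gamma_0(N)).
\end{equation}

\begin{lemma}\label{lem:lambda}
\textup{i)} There is a polynomial $\tau$ in $U$ and finitely many $T_\ell$ such that $(U/\beta)^n\tau\psi\to\lambda(\psi)f^\beta$ in $B$, for all $\psi\in B$.

\textup{ii)} The functional $\lambda$ factors through $M_k^\dagger/\theta^{k-1}M_{2-k}^\dagger$.
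\end{lemma}

\begin{proof}
For (i), choose $\tau$ to fix $f^\beta$ and kill $B'$. For (ii), recall that the quotient is finite-dimensional \cite{Col96}. Let $\m$ be the maximal ideal of the Hecke algebra attached to $f^\beta$, and let $\pi$ be the projection from $M_k^\dagger$ to the $\m$-primary part of the quotient. We have $\m B'=B'$ and $(U-\beta)B''=B''$, so $\pi$ kills $B'\oplus B''$. Thus $\pi(\psi)=\lambda(\psi)\pi(f^\beta)$. Finally $\pi(f^\beta)\neq0$, because $f^\beta$ is not $\theta$-critical.
\end{proof}

\subsection{The Coleman family}
Let $l$ vary in a small closed disc about $0$, and consider overconvergent families of weight $z\mapsto z^k\langle z\rangle^{2l}$. Those of slope at most $v_p(\beta)$ form a finite free direct summand, compatibly with specialization \cite{Col97}. After shrinking the disc, the Hecke idempotent that cuts out $Ef^\beta$ at $l=0$ lifts. Its image is free of rank one, spanned by the Coleman family $\mathbf f$ through $f^\beta$. So $\lambda=\lambda_0$ belongs to an analytic family of functionals $\lambda_l$, given by the coefficient of $\mathbf f$; compare \cite[\S4]{Loe}.

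Let $I$ be the set of positive multiples of $(p-1)p^a$, for a fixed large $a$. For $l\in I$ the family $\mathbf f$ specializes to a $p$-stabilization, with $U$-eigenvalue $\beta_l$, of a newform $f_l\in S_{k+2l}(\Gamma_0(N))$. Define $\cE_l$ and $\cE_l^*$ by replacing $(k,\beta)$ with $(k+2l,\beta_l)$. Then \eqref{eq:classical} holds in weight $k+2l$, for $\lambda_l$, $f_l$ and $\cE^*_l$.

\subsection{The Gross--Zagier series}
For an ideal class $\cA$ of $K$, let $R_\cA(n)$ be the number of integral ideals of norm $n$ in $\cA$, with $R_\cA(0)=\frac12$. Let $n\geq1$ and $d\mid n$. If $\gcd(d,n/d,D)>1$, put $\epsilon_\cA(n,d)=0$. Otherwise write $-D=D_1D_2$ as a product of discriminants with $|D_2|=\gcd(d,D)$, and put
\[
\epsilon_\cA(n,d)=\Big(\frac{D_1}{d}\Big)\Big(\frac{D_2}{-Nn/d}\Big)\chi_{D_1,D_2}(\cA),
\]
where $\chi_{D_1,D_2}$ is the genus character. By \cite[IV, \S4]{GZ},
\begin{equation}\label{eq:odd}
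\epsilon_\cA(n,n/d)=-\epsilon_\cA(n,d)\qquad\text{if $D\mid nN+n'$ and $R_\cA(n')\neq0$.}
\end{equation}
Define
\begin{gather*}
\sigma_{l,\cA}(n)=\sum_{d\mid n}\epsilon_\cA(n,d)(n/d)^{2l},\qquad
\sigma'_{\cA}(n)=\sum_{d\mid n}\epsilon_\cA(n,d)\log_p(n/d^2),\\
P_l(x,y)=\sum_{i=0}^r\binom ri\binom{r+2l}{i}(-x)^{r-i}y^i,
\end{gather*}
with $\sigma_{l,\cA}(0)=-\frac12L(-2l,(\frac{-D}{\cdot}))$ and $\sigma'_\cA(0)=0$. Note that $P_0(x,y)$ is $(x+y)^r$ times the $r$-th Legendre polynomial at $\frac{y-x}{y+x}$. For $l\in I$ put
\begin{align*}
\Psi_l&=\sum_{m\geq0}q^m\sum_{nN+n'=mD}P_l(nN,n')\sum_\cA R_\cA(n')\sigma_{l,\cA}(n),\\
\Psi'&=\sum_{m\geq0}q^m\sum_{nN+n'=mD}P_0(nN,n')\sum_\cA R_\cA(n')\sigma'_{\cA}(n),
\end{align*}
where $n,n'\geq0$. A superscript $\flat$ means that only the terms with $p\nmid n$ are kept. We write $G=(\Psi')^\flat$.

The next identity accounts for all the Euler factors, on both sides of the formula. Its case $t=1$ goes back to \cite{PR,Nek95}.

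\begin{lemma}\label{lem:euler}
Let $(\Psi,t)$ be $(\Psi_l,p^{2l})$ or $(\Psi',1)$. Then
\[
(U-p^r)^2(U-tp^r)^2\,\Psi=U^2(U^2-tp^{2r})\,\Psi^\flat .
\]
\end{lemma}

\begin{proof}
Write $\sigma_\cA$ for $\sigma_{l,\cA}$ or $\sigma'_\cA$, and put $[a]=1+t+\dots+t^{a-1}$. We have $(\frac{D_1}{p})=(\frac{D_2}{p})=\chi_{D_1,D_2}(\p)$. Hence for $p\nmid n$,
\begin{equation}\label{eq:mult}
\sigma_\cA(p^an)=[a+1]\,\sigma_{\cA\p^a}(n),\qquad
R_\cA(p^bn)=\sum_{c=0}^bR_{\cA\p^{b-2c}}(n).
\end{equation}
Moreover $\sigma_\cA$ depends only on $\cA$ modulo squares. Let $w(n,n')$ be the term of $\Psi$ indexed by $(n,n')$, summed over $\cA$. It follows that
\[
w(p^in,p^in')=C\,p^{ri}\,[v_p(n)+i+1]\,(v_p(n')+i+1)
\]
with $C$ independent of $i$; if $n$ or $n'$ is zero, the corresponding factor is omitted. With $Y=p^rX$ we deduce that
\[
(1-Y)^2(1-tY)^2\sum_{i\geq0}w(p^in,p^in')X^i
\]
is a polynomial of degree at most $3$, and that it equals $(1-tY^2)w(n,n')$ if $p\nmid nn'$.

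Fix $m\geq1$. A solution of $nN+n'=p^amD$ is uniquely either $p^a$ times a solution for $m$, or $p^i$ times a solution for $p^{a-i}m$ with $i<a$ and both entries prime to $p$. Therefore
\[
(1-Y)^2(1-tY)^2\sum_{a\geq0}a_{p^am}(\Psi)X^a-(1-tY^2)\sum_{a\geq1}a_{p^am}(\Psi^\flat)X^a
\]
is a polynomial of degree at most $3$. Its coefficient of $X^4$ gives the lemma at $q^m$. Both sides have constant term zero: if $r>0$ then $P_l(0,0)=0$, and if $r=0$ then $U-p^r$ kills constants.
\end{proof}

\section{$p$-adic heights of Heegner cycles}

\subsection{Heegner cycles and local heights away from $p$}
Let $X=X_0(N)$. As usual, constructions that need a universal elliptic curve are made on $X(N)$, and one then takes invariants. Let $V$ be the parabolic $p$-adic cohomology of $X$ with coefficients in $\mathrm{Sym}^{2r}$, twisted by $r+1$. It is a Hecke-stable orthogonal sum $V_f\oplus V'$. Choose an isotropic complement $W'$ to $\Fil^0$ in $\Dcris(V')$, and put $W=D_\beta\oplus W'$. Let $h$ be the height pairing on $H^1_{\rm f}(K,V)$ defined by $W$ at both places above $p$. It is the orthogonal sum of $h^{\rm Nek}_{\beta,K}$ and a pairing for $V'$.

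Let $y\in X$ be a point whose elliptic curve $A_y$ has complex multiplication by an order of $K$. Let $[y]$ be the cycle on $A_y^{2r}$ obtained by applying Scholl's projector to the $r$-th power of the graph of $\sqrt{-D}\in\mathrm{End}(A_y)\otimes\QQ$, normalized as in \cite{Nek95,BPS}. An isogeny $A_y\to A_{y'}$ of degree $m$ sends its class to $m^r$ times the class of $[y']$. Let $y$ run over the conjugates over $K$ of a Heegner point of conductor one, and put
\[
x=x'=\sum_y[y]\quad(r>0),\qquad
x=\sum_y([y]-[\infty]),\quad x'=\sum_y([y]-[0])\quad(r=0).
\]
These cycles have the same class $z\in H^1_{\rm f}(K,V)$, by the Manin--Drinfeld theorem if $r=0$. Its component in $V_f$ is $z_f$.

Call $m\geq 1$ \emph{admissible} if it is prime to $N$ and is not the norm of an integral ideal of $K$. Then $m$ is admissible if and only if $pm$ is. For admissible $m$ the cycles $x$ and $T_mx'$ have disjoint supports, and
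\begin{equation}\label{eq:sum}
h(z,T_mz)=\sum_vh_v(x,T_mx'),
\end{equation}
where $v$ runs over the finite places of $K$ and $h_v$ is the local height of the mixed extension attached to the two cycles \cite[\S\S4--5]{Nek93}, \cite[II.1]{Nek95}. For $v\nmid p$ this local height is an intersection number times $\log_p\mathrm{N}v$, and it does not depend on $W$.

\begin{theorem}[Gross--Zagier, Nekov\'a\v{r}]\label{thm:away}
For admissible $m$,
\[
\sum_{v\nmid p}h_v(x,T_mx')=-4^r\binom{2r}{r}^{-1}a_m(\Psi').
\]
\end{theorem}

This is \cite[III, \S9 and IV, \S4]{GZ} for $r=0$ and \cite[II.4]{Nek95} for $r>0$, summed over ideal classes. See also \cite[\S\S5, 7]{Shn}.

\subsection{Coleman primitives}
For the rest of this section fix a place $v\mid p$ of $K$, and work over $K_v=\Qp$. Let $\cL=\mathrm{Sym}^{2r}\mathcal H^1_{\rm dR}$, with its Hodge filtration, its Gauss--Manin connection $\nabla$ and its pairing $\langle\,,\rangle$. Put $\Omega=\Omega^1_X(\log\mathrm{cusps})$ if $r>0$, and $\Omega=\Omega_X^1$ if $r=0$. Sections of $\Fil^{2r}\cL\otimes\Omega$ are modular forms of weight $k$ (cusp forms if $r=0$). Let $e_y\in\Fil^r\cL_y$ be the de Rham class of $[y]$. For a section $F$ of $\cL$ and a cycle $b=\sum n_y[y]$, put
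\[
\langle F,b\rangle=\sum n_y\langle F(y),e_y\rangle .
\]
This vanishes if $F$ is a section of $\Fil^{r+1}\cL$. The Hecke operators are given by $(T_mF)(y)=\sum\gamma^*F(y')$, the sum being over isogenies $\gamma\colon A_y\to A_{y'}$ of degree $m$. Thus $\langle T_mF,b\rangle=\langle F,T_mb\rangle$.

Let $Z\subset X^{\rm rig}$ be the ordinary locus. Let $S$ be the support of $x$, and let $Z_S$ be the complement in $Z$ of the residue discs of $S$. Let $\Fr\colon Z\to Z$ be the lift of Frobenius given by the quotient by the canonical subgroup. At a Heegner point this subgroup is $A_y[v]$, so $\Fr$ permutes the Heegner points in $S$. It also fixes the cusps $0$ and $\infty$. In particular it preserves $Z_S$.

On $Z$ we have $T_p=\Phi+U$, where $\Phi$ is the term given by the canonical subgroup. Thus $\Phi$ is pull-back along $\Fr$, and $U$ is the trace along $\Fr$. Both operators also act on $\cL$-valued differentials. They commute with $\nabla$ and the $T_\ell$, and they preserve the filtration and overconvergence. We have
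\begin{equation}\label{eq:hecke}
U\Phi=p^{k-1},\qquad T_{p^{n+1}}=U^{n+1}+\Phi T_{p^n},\qquad
\langle\Phi F,x'\rangle=p^r\langle F,x'\rangle .
\end{equation}
The second identity sorts the subgroups of order $p^{n+1}$ according to whether they contain the canonical subgroup. The third holds because the canonical isogeny sends $e_y$ to $p^re_{\Fr(y)}$.

We recall some standard facts; see \cite{Col94,Col96} and \cite[\S3]{BDP}. Let $H^1(Z)\subset H^1(Z_S)$ be the cohomology groups of the overconvergent complexes $\cL\to\cL\otimes\Omega$. They are finite-dimensional rigid cohomology groups with Frobenius $\Phi$, and
\[
\Dcris(V)\subset H^1(Z)\subset M_k^\dagger/\theta^{k-1}M^\dagger_{2-k}.
\]
Here $\varphi$ corresponds to $p^{-r-1}\Phi$, and $\Fil^0$ to $\Fil^{r+1}$. The quotient $H^1(Z_S)/\Dcris(V)$ is a space of residues, and the eigenvalues of $\Phi$ on $H^1(Z_S)$ are Weil numbers of weight at least $2r+1$. Let $Q$ be the characteristic polynomial of $\Phi$ on $H^1(Z_S)$.

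A \emph{discwise section} of $\cL$ is a collection of analytic sections on the residue discs, the cuspidal discs being omitted if $r>0$. On the horizontal sections over any such disc, Frobenius has weight $2r$. Hence $Q(\Phi)$ is bijective on horizontal discwise sections. Likewise $Q(p^r)\neq0$.

\begin{lemma}\label{lem:coleman}
In this lemma, sections of $\cL$ are taken modulo constants if $r=0$.

\textup{i)} For each overconvergent section $\omega$ of $\cL\otimes\Omega$ on $Z_S$, there is a unique discwise section $F_\omega$ such that $\nabla F_\omega=\omega$ and $Q(\Phi)F_\omega$ is overconvergent. The same holds on $Z$, compatibly with restriction.

\textup{ii)} We have $F_{\nabla u}=u$ for overconvergent $u$. The map $\omega\mapsto F_\omega$ commutes with $\Phi$ and $U$, and on $Z$ also with the $T_\ell$.

\textup{iii)} The linear form $\mu(\psi)=\langle F_\psi,x'\rangle$ on overconvergent forms of weight $k$ (cuspidal if $r=0$) is continuous for the norm of each $B$.
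\end{lemma}

\begin{proof}
If $r>0$, then $\cL$ has no non-zero horizontal section on either of the connected affinoids $Z$ and $Z_S$. Indeed, on the Tate curve such a section is a multiple of the $2r$-th power of the unit root vector. It is therefore fixed by $\Phi$, which is impossible in weight $2r>0$. If $r=0$, the horizontal sections are the constants.

For (i), write $Q(\Phi)\omega=\nabla u_\omega$ with $u_\omega$ overconvergent; we have just seen that $u_\omega$ is unique. If $F$ is any discwise primitive of $\omega$, then $Q(\Phi)F-u_\omega$ is horizontal. So there is exactly one horizontal correction of $F$ for which $Q(\Phi)F=u_\omega$.

All of (ii) follows from uniqueness, except the assertion about $U$. As $\Phi$ is bijective on cohomology, we can write $\omega=\Phi\omega_1+\nabla u$. Then $UF_\omega=p^{k-1}F_{\omega_1}+Uu=F_{U\omega}$.

For (iii), the last identity of \eqref{eq:hecke} gives $\mu(\psi)=\langle u_\psi,x'\rangle/Q(p^r)$. The map $\psi\mapsto u_\psi$ takes values in the Banach space of sections of $\cL$ on $Z$, on which $\nabla$ is continuous and injective. Its graph is therefore closed, so it is continuous.
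\end{proof}

When $r=0$ we extend $\mu$ linearly to $M_2^\dagger$. The cusp forms are closed and of finite codimension in each $B$, so $\mu$ remains continuous.

\subsection{Local heights at primes above $p$}
Consider de Rham classes on $X\setminus S$ whose residue is a multiple of $x$. (If $r>0$, their residues at the cusps are thus zero.) They form an extension $H_x\subset H^1(Z_S)$ of a line by $\Dcris(V)$, which is the Dieudonn\'e module of the Abel--Jacobi extension of $x$. By weights, there is a unique $\xi\in H_x$ with residue $x$ and $\Phi\xi=p^{r+1}\xi$. Since $e_y\in\Fil^r$ and $W$ splits the Hodge filtration, there is a unique $w\in W$ with $\xi+w\in\Fil^{r+1}$. Choose
\begin{equation}\label{eq:omega}
\omega\in H^0\big(X,\Fil^r\cL\otimes\Omega(S)\big)\qquad\text{with}\qquad[\omega]=\xi+w .
\end{equation}
This is possible because $H^1(X,\Fil^{r+1}\cL)=0$: the graded pieces of $\Fil^{r+1}\cL$ are positive powers of $\Omega^1_X(\log\mathrm{cusps})$.

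\begin{lemma}\label{lem:local}
If $m$ is admissible, then $T_mx'$ is supported on $Z_S$, and
\[
h_v(x,T_mx')=c\,\langle F_\omega,T_mx'\rangle
\]
with a constant $c$ that does not depend on $m$.
\end{lemma}

The constant depends only on normalizations, and we will not need its value.

\begin{proof}
Since $p$ splits, the Heegner points are the canonical lifts of their ordinary reductions. An isogeny of degree $m$ between two of these reductions would lift, and $m$ would be the norm of an ideal. Also $T_m$ preserves the cusp $0$, which is distinct from $\infty$ modulo $p$. This proves the first assertion.

Local heights are additive, and a finite base extension $L/\Qp$ multiplies them by $[L:\Qp]$. So it suffices to prove
\[
h_L(x,b)=c\,\mathrm{Tr}_{L/\Qp}\langle F_\omega,b\rangle
\]
for $b=[y]$ (if $r>0$) or $b=[y]-[0]$ (if $r=0$), where $y\in Z_S(L)$ is a CM point. Let $T$ be the support of $b$. The mixed extension $M$ attached to $x$ and $b$ is a subquotient of the \'etale cohomology of $X\setminus S$ relative to $T$, obtained by pulling back along $x$ and pushing out along $b$. Its graded pieces are $E(1)$, $V$ and $E$.

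The points of $S$, the points of $T$ and the cusps have distinct reductions. Apply the comparison theorem for relative cohomology \cite[\S3]{Bei} to the Kuga--Sato variety with the fibres over $S$ removed (and the cuspidal fibres too, if $r>0$), relative to the fibres over $T$. This pair has good reduction, with a relative normal crossings boundary. So $M$ is crystalline, and $\DdR(M)$ is the corresponding subquotient of relative de Rham cohomology. Its Frobenius is that of log crystalline cohomology, or equivalently \cite{Shi} of rigid cohomology. Omitting $\otimes E$, we have an exact sequence
\[
0\longrightarrow L\longrightarrow\DdR(M)\longrightarrow H_x\otimes L\longrightarrow0 .
\]
By weights it has a unique Frobenius-equivariant section $s$.

Let $\tilde\omega\in\Fil^0\DdR(M)$ be the lift of $[\omega]$. Nekov\'a\v{r}'s definition of the local height \cite[\S\S4.7--4.8]{Nek93}, recalled in \cite[\S\S4, 6]{Bes}, now reads as follows. Regard $M$ as an extension of $E$. Up to sign, its Bloch--Kato logarithm is $\tilde\omega-s(\xi)$, whose image in $\DdR(V)$ is $w\in W$. One subtracts $s(w)$ to get an element of $L$, and takes its trace to $\Qp$. Thus $h_L(x,b)$ is a fixed multiple of $\mathrm{Tr}_{L/\Qp}(\tilde\omega-s[\omega])$.

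It remains to compute $s$. We may do so after restricting to $Z_S$, since restriction is injective on cohomology. There a relative class is a pair $(\eta,F)$, where $\eta$ is an overconvergent differential and $F$ is a primitive of $\eta$ on the residue discs of $T$. Pairs are taken modulo those of the form $(\nabla u,u)$ with $u$ overconvergent. If the residue field of $L$ has $p^d$ elements, then $\Fr^d$ preserves these discs, and the $L$-linear Frobenius is $\Phi^d$ on both entries. By Lemma~\ref{lem:coleman}(ii), the map $[\eta]\mapsto(\eta,F_\eta)$ is well defined and commutes with Frobenius. So it induces $s$. On the other hand, $\omega$ is a section of $\Fil^r\cL\otimes\Omega(S)$, so $\tilde\omega$ is represented by $(\omega,F)$ with $F$ vanishing at the points of $T$. Pushing out along $b$ gives $\tilde\omega-s[\omega]=-\langle F_\omega,b\rangle$, as required.
\end{proof}

\begin{proposition}\label{prop:atp}
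Put $c_v(m)=h_v(x,T_mx')$. There are a form $\phi_v\in M_k^\dagger$ with $\lambda(\phi_v)=0$, and a linear form $\mu_v$ on $M_k^\dagger$ that is continuous on each $B$, such that
\[
\big((U-p^r)^2c_v\big)(m)=\mu_v(\bT_m\phi_v)\qquad\text{for all admissible $m$.}
\]
\end{proposition}

\begin{proof}
The differential $\omega$ has simple poles along $S$, with residue $x$. Its trace $U\omega$ along $\Fr$ therefore has simple poles along $S$, with residue $p^rx$. Hence $(U-p^r)\omega$ has no pole along $S$, and it is an overconvergent section of $\Fil^r\cL\otimes\Omega$ on all of $Z$. By the Kodaira--Spencer isomorphism, $\nabla$ maps $\mathrm{gr}^{i+1}\cL$ isomorphically onto $\mathrm{gr}^i\cL\otimes\Omega$ for $r\leq i<2r$. So we can write
\[
(U-p^r)\omega=\phi+\nabla u ,
\]
where $\phi\in M_k^\dagger$ and $u$ is an overconvergent section of $\Fil^{r+1}\cL$. By Lemma~\ref{lem:coleman} we have $(U-p^r)F_\omega=F_\phi+u$.

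On cohomology $U=p^{k-1}\Phi^{-1}$. Hence $U\xi=p^r\xi$, and \eqref{eq:omega} gives $[\phi]=(U-p^r)w$. By Lemma~\ref{lem:lambda}(ii), $\lambda$ is defined on $H^1(Z)$. It kills $\Dcris(V')$, where the $T_\ell$-eigensystem of $f$ does not occur. It also kills $D_\beta$, where $\Phi=\beta$ and so $U=\alpha\neq\beta$. Thus $\lambda(w)=0$, and $\lambda(\phi)=(\beta-p^r)\lambda(w)=0$.

Now let $m=m_0p^n$ be admissible, with $p\nmid m_0$. By Lemma~\ref{lem:local} we have $c_v(m)=c\langle T_{p^n}T_{m_0}F_\omega,x'\rangle$. The last two identities of \eqref{eq:hecke} then give
\[
c_v(pm)-p^rc_v(m)=c\,\langle U^{n+1}T_{m_0}F_\omega,x'\rangle .
\]
Applying $U-p^r$ to this sequence, we get
\[
\big((U-p^r)^2c_v\big)(m)=c\,\langle U^{n+1}T_{m_0}(F_\phi+u),x'\rangle=c\,\mu(\bT_mU\phi),
\]
because sections of $\Fil^{r+1}\cL$ pair to zero with $x'$. Take $\phi_v=U\phi$ and $\mu_v=c\mu$.
\end{proof}

\section{The $p$-adic $L$-function over $K$}

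\subsection{Definition and interpolation property}\label{ss:interp}
For $l\in I$ and $1\leq j\leq k+2l-1$, put
\begin{align*}
\Lambda(l,j)&=\frac{\sqrt D\,\Gamma(j)^2\,L({f_l}_{/K},j)}{2^{k+2l-1}(2\pi)^{2j}\langle f_l,f_l\rangle_N},\\
\mathcal V(l,j)&=\Big(1-\frac{p^{j-1}}{\beta_l}\Big)\Big(1-\frac{p^{k+2l-1-j}}{\beta_l}\Big).
\end{align*}
The Rankin--Selberg $p$-adic $L$-function of $\mathbf f$ over $K$ (see \cite{Loe}) is an analytic function $\sL(l,s)$ satisfying
\begin{equation}\label{eq:interp}
\sL(l,j)=\frac{\mathcal V(l,j)^2}{\cE_l\,\cE_l^*}\,\Lambda(l,j)
\qquad\text{for such $(l,j)$ with } j\equiv k/2\bmod(p-1).
\end{equation}
In the notation of \cite[Definition 4.3.1]{BPS}, it is $-i\sqrt D\,L_p(\mathscr D^{\rm RS}_{\mathbf f/K},s)$ in weight $k+2l$, and that definition reads
\begin{equation}\label{eq:kob}
L^{\rm Kob}_{p,\beta}(f_{/K},s)=\cE\,\cE^*\,\langle N\rangle^{2s-k}\,\sL(0,s).
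\end{equation}
We use nothing about $\sL$ beyond its analyticity and \eqref{eq:interp}.

\subsection{The derivative}
Put $\vartheta_\cA=\sum_{n\geq0}R_\cA(n)q^n$ and $E_{l,\cA}=\sum_{n\geq0}\sigma_{l,\cA}(n)q^{nN}$. These are a theta series of weight $1$ and an Eisenstein series of weight $2l+1$, both on $\Gamma_1(ND^2)$. In terms of the Rankin--Cohen bracket
\[
[\vartheta,E]_r=\sum_{i=0}^r(-1)^i\binom ri\binom{r+2l}{i}\theta^i\vartheta\cdot\theta^{r-i}E ,
\]
the definition of $\Psi_l$ says that
\begin{equation}\label{eq:bracket}
\Psi_l=(-1)^r\sum_\cA U_D\,[\vartheta_\cA,E_{l,\cA}]_r .
\end{equation}

\begin{theorem}[Gross--Zagier]\label{thm:rankin}
Let $l\in I$. The series $\Psi_l$ lies in $M_{k+2l}(\Gamma_0(N))$, and this remains true if $N$ is replaced throughout by any product of split primes. The coefficient of $f_l$ in $\Psi_l$ is
\[
-D^{r+2l}\binom{2r+2l}{r}\Lambda\big(l,\tfrac k2+2l\big).
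\]
\end{theorem}

This is the computation of critical values in \cite[IV, \S\S1--3 and \S5]{GZ}, summed over ideal classes. In our normalization the constant arises as follows. Let $\delta$ be the Maass--Shimura operator. Unfolding, followed by the trace from level $ND$ to level $N$, gives
\[
\Lambda\big(l,\tfrac k2+2l\big)=\frac{(-1)^{r+l+1}}{D^{r+2l}}\cdot
\frac{\big\langle f_l,\sum_\cA U_D(\vartheta_\cA\,\delta^rE_{l,\cA})\big\rangle_N}{\langle f_l,f_l\rangle_N}.
\]
The holomorphic projection of $\vartheta\,\delta^rE$ is $\binom{2r+2l}{r}^{-1}[\vartheta,E]_r$, and $l$ is even.

\begin{proposition}\label{prop:analytic}
The series $G$ lies in $M_k^\dagger$, and
\[
\frac{d}{ds}L^{\rm Kob}_{p,\beta}(f_{/K},s)\Big|_{s=\frac k2}
=-D^{-r}\binom{2r}{r}^{-1}\cE\,\cE^*\,\lambda(G).
\]
\end{proposition}

\begin{proof}
We first show that the $\Psi_l^\flat$ form an overconvergent family. They are obtained by replacing $E_{l,\cA}$ in \eqref{eq:bracket} with its $p$-depletion. This is a linear combination, with constant coefficients, of the series
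\[
\sum_{p\nmid de}\Big(\frac{D_1}{d}\Big)\Big(\frac{D_2}{e}\Big)\langle e\rangle^{2l}q^{N|D_2|de},
\]
which are the standard overconvergent Eisenstein families. A bracket of fixed order $r$ preserves overconvergent families. Indeed it is $\binom{2r+2l}{r}$ times the overconvergent projection of $\vartheta\,\delta^rE$, and this projection has poles only in weights $2,\dots,2r$; see \cite[\S3.3]{Urb} and \cite[\S\S3--4]{Loe}. So the $\Psi^\flat_l$ are specializations of an overconvergent family $\boldsymbol\Psi$ of tame level $\Gamma_1(ND^2)$, over a disc about $l=0$.

Let $\Psi_{l,i}$ be the series $\Psi_l$ formed with $Np^i$ in place of $N$. This substitution replaces $\sigma_{l,\cA}$ with $\sigma_{l,\cA\p^i}$. The first identity of \eqref{eq:mult} therefore gives
\[
\Psi_l^\flat=\Psi_{l,0}-(1+p^{2l})\Psi_{l,1}+p^{2l}\Psi_{l,2}.
\]
By Theorem~\ref{thm:rankin}, $\Psi_l^\flat$ has level $\Gamma_0(Np^2)$. Hence $\boldsymbol\Psi$ agrees with its normalized trace to tame level $\Gamma_0(N)$ at every $l\in I$, and so it has tame level $\Gamma_0(N)$.

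By \eqref{eq:odd}, every term $R_\cA(n')\sum_d\epsilon_\cA(n,d)\langle n/d\rangle^{2l}$ in the $q$-expansion of $\boldsymbol\Psi$ vanishes at $l=0$. Its derivative there is $R_\cA(n')\sigma'_\cA(n)$, because $2\log_p(n/d)=\log_p(n/d^2)+\log_pn$. Thus $\boldsymbol\Psi/l$ is an overconvergent family whose value at $l=0$ is $G$. In particular $G\in M_k^\dagger$, and $\lambda_l(\Psi_l^\flat)/l\to\lambda(G)$ as $l\to0$ $p$-adically in $I$.

Next apply $\lambda_l$ to the identity of Lemma~\ref{lem:euler}. This gives
\[
\cE_l\,\lambda_l(\Psi_l^\flat)=\mathcal V\big(l,\tfrac k2+2l\big)^2\lambda_l(\Psi_l).
\]
Combining this with \eqref{eq:classical}, Theorem~\ref{thm:rankin} and \eqref{eq:interp}, we obtain
\[
\sL\big(l,\tfrac k2+2l\big)=-D^{-r-2l}\binom{2r+2l}{r}^{-1}\lambda_l(\Psi^\flat_l)\qquad(l\in I).
\]
On the other hand $\sL(l,\frac k2+l)=0$ for $l\in I$, because the functional equation of $L({f_l}_{/K},s)$ has sign $-1$. Subtract, divide by $l$ and let $l\to0$. We find that
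\[
\frac{\partial\sL}{\partial s}\big(0,\tfrac k2\big)=-D^{-r}\binom{2r}{r}^{-1}\lambda(G).
\]
Since also $\sL(0,\frac k2)=0$, the proposition follows from \eqref{eq:kob}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $g$ run over the newforms of weight $k$ and level dividing $N$, and let $z_g$ be the $g$-isotypic component of $z$. The cusp form $\mathcal F=\sum_gh(z,z_g)\,g$ satisfies $a_m(\mathcal F)=h(z,T_mz)$ for $m$ prime to $N$. By \eqref{eq:classical},
\begin{equation}\label{eq:F}
\lambda(\mathcal F)=h^{\rm Nek}_{\beta,K}(z_f,z_f)/\cE^* .
\end{equation}
For admissible $m$, equation \eqref{eq:sum} and Theorem~\ref{thm:away} give
\[
a_m(\mathcal F)+4^r\binom{2r}{r}^{-1}a_m(\Psi')=\sum_{v\mid p}c_v(m).
\]
Apply $(U-p^r)^4$ to both sides. By Lemma~\ref{lem:euler} and Proposition~\ref{prop:atp},
\begin{equation}\label{eq:key}
a_1(\bT_m\Delta)=\sum_{v\mid p}\mu_v\big(\bT_m(U-p^r)^2\phi_v\big)\qquad\text{for admissible $m$,}
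\end{equation}
where
\[
\Delta=(U-p^r)^4\mathcal F+4^r\binom{2r}{r}^{-1}U^2(U^2-p^{2r})G .
\]
The form $\Delta$ is overconvergent by Proposition~\ref{prop:analytic}. Choose $B$ containing $\Delta$ and the two forms $\phi_v$, and let $\tau$ be as in Lemma~\ref{lem:lambda}(i).

There are infinitely many primes $\ell$ inert in $K$ with $a_\ell(f)\neq0$. Otherwise strong multiplicity one would identify $f$ with its twist by $(\frac{-D}{\cdot})$, which has level $ND^2$. Choose such an $\ell$ for which $T_\ell$ does not occur in $\tau$. Every integer $\ell m'$ with $m'$ prime to $\ell N$ is admissible, and $U^n\tau$ is a linear combination of the corresponding $\bT_{m'}$. So \eqref{eq:key} holds with $T_\ell(U/\beta)^n\tau$ in place of $\bT_m$. Let $n\to\infty$. Since each $\mu_v$ is continuous and $\lambda(\phi_v)=0$, the right side tends to $0$. The left side tends to $a_\ell(f)\lambda(\Delta)$. Hence $\lambda(\Delta)=0$.

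By \eqref{eq:F}, this says that
\[
\Big(1-\frac{p^r}{\beta}\Big)^4h^{\rm Nek}_{\beta,K}(z_f,z_f)
=-4^r\binom{2r}{r}^{-1}\cE\,\cE^*\,\lambda(G).
\]
By Proposition~\ref{prop:analytic}, the right side is $(4D)^r$ times the derivative of $L^{\rm Kob}_{p,\beta}(f_{/K},s)$ at $s=k/2$. \qed

\end{document}
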